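\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{T-main}}
\newtheorem*{maincor}{Corollary \ref{C-main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title{Exotic homology manifolds in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed ENR homology $n$--manifold homotopy equivalent to $S^n$,
$n\geq4$, is shown to embed in $S^{n+2}$, as the fixed set of a semifree action
of any prescribed nontrivial finite cyclic group. Thus nonresolvable homology
manifolds occur in Euclidean space with codimension two, the least possible.
\end{abstract}

\maketitle

\section{Introduction}

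Quinn \cite{Q83,Q87} attached to each connected ENR homology manifold $X$ of
dimension $n\geq5$ an index $\imath(X)\in1+8\Z$. It can be computed on any
nonempty open subset, it is unchanged on passing to $X\times\R$, and it equals
$1$ exactly when $X$ is a cell-like image of a manifold. By the theorem of
Edwards \cite{Ed,Da}, a homology manifold of index $1$ with the disjoint discs
property is a manifold. Bryant, Ferry, Mio and Weinberger \cite{BFMW93,BFMW96}
showed that the other values occur: for $n\geq6$, each element of $1+8\Z$ is the
index of a closed ENR homology $n$--manifold homotopy equivalent to $S^n$. (The
correction \cite{Err,HLWW} to their general existence theorem concerns Poincar\'e
complexes admitting no degree one normal map, and does not affect spheres.) A
homology manifold with $\imath(X)\neq1$ is called \emph{exotic}.

An exotic homology manifold, being an ENR, lies in some Euclidean space. How
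small can the codimension be? It cannot be one, for a simple reason recalled in
Proposition \ref{P-one}. In codimension at least three the complement may be
locally simply connected, and controlled surgery with trivial local fundamental
group is available; see Bryant and Mio \cite{BM} for embedding theory in this
range, and Weinberger \cite{We} for the relation with group actions that are not
locally linear. Codimension two lies outside that theory. As far as we know, it
has been open whether an exotic homology manifold can lie in a manifold with
codimension two, and whether it can be the codimension two fixed set of a
periodic homeomorphism. We answer both questions.

\begin{mainthm}
Let $X$ be a closed ENR homology $n$--manifold homotopy equivalent to $S^n$, with
$n\geq4$, and let $r\geq2$. There is an action of $\Z/r$ on $S^{n+2}$ whose fixed
set is homeomorphic to $X$ and which is free off the fixed set. The orbit space
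is homeomorphic to $S^{n+2}$.
\end{mainthm}

\begin{maincor}
For every $n\geq6$ and every $i\in1+8\Z$ there is a closed ENR homology
$n$--manifold of index $i$ in $\R^{n+2}$. For $i\neq1$ there is none in
$\R^{n+1}$.
\end{maincor}

The proof rests on the matrices
$$\psi_0=\begin{pmatrix}
1&0&0&1&0&0&0&0\\ 0&1&1&0&0&0&0&0\\ 0&0&1&1&0&0&0&0\\ 0&0&0&1&1&0&0&0\\
0&0&0&0&1&1&0&0\\ 0&0&0&0&0&1&1&0\\ 0&0&0&0&0&0&1&1\\ 0&0&0&0&0&0&0&1
\end{pmatrix},\qquad
\alpha(z,u)=\begin{pmatrix}1-z&zu-z-u\\1&1-u\end{pmatrix}.$$
Here $\psi_0+\psi_0^T$ is the form $E_8$, and $\alpha$ is the almost symmetric
form of $T^2$. Using the product formula of Clauwens \cite{Cl}, Mio and Ranicki
\cite{MR} proved that
$$\psi_0\otimes\alpha(z_1,z_2)\otimes\dots\otimes\alpha(z_{2m-1},z_{2m})$$
represents the surgery obstruction $E_8\times T^{2m}$, which carries Quinn's
index. They use this matrix through the quadratic form it determines. We use the
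matrix itself, as the Seifert matrix of a wild knot. Since $\alpha$ is
skew-hermitian up to a nilpotent error, the Alexander module of this knot is
governed by the Alexander polynomial of $\psi_0$. That polynomial is cyclotomic,
and is a unit at most roots of unity. So the obstruction which keeps $X$ from
being a manifold can be stored in an Alexander module which the homology of the
complement, and of its $r$--fold cover, does not see.

This is a controlled counterpart of Kervaire's realization of Seifert matrices
\cite{Ke}, by which the Milnor exotic spheres embed in codimension two. Surgery
to a homology equivalence in codimension two is due to Cappell and Shaneson
\cite{CS} and Matsumoto \cite{Ma}. Periodic maps of spheres with knotted fixed
sets were obtained from branched covers by Giffen \cite{Gi}, Brieskorn \cite{Bri}
and Sumners \cite{Su}. We consider only homotopy spheres $X$, and the theorem says
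nothing about the existence of exotic examples in dimensions four and five.

Sections \ref{S-alg} and \ref{S-surg} recall the controlled algebra and surgery
we need. The matrices are studied in Sections \ref{S-seif} and \ref{S-forms}. The
complement of $X$ is constructed in Section \ref{S-odd} for odd $n$ and in
Section \ref{S-even} for even $n$. In Section \ref{S-comp} we show that adding $X$
to it gives a sphere, and Section \ref{S-main} completes the proofs.

\section{Controlled algebra}\label{S-alg}

Until Section \ref{S-main}, $X$ and $r$ are as in the theorem. Let
$C=X\times[0,1]/X\times0$, identify $X$ with $X\times1$, and put $O=C-X$. Then $O$
is a contractible oriented ENR homology $(n+1)$--manifold. If $Z$ is a space with
a map to $C$ and $W\subset C$, we write $Z|W$ for the preimage of $W$.

We work with continuous control at $X$, as in \cite{ACFP,CP,Pe}. An
\emph{entourage} is a symmetric open neighbourhood $E$ of the diagonal in
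$O\times O$ whose closure in $C\times C$ meets $X\times C$ only in points $(x,x)$.
Finite unions and composites of entourages are contained in entourages. For
$W\subset O$ put $W^E=\{y: (y,w)\in E\text{ for some }w\in W\}$. Given $E$, every
neighbourhood $W$ in $C$ of a point $x\in X$ contains a neighbourhood $W'$ with
\begin{equation}\label{E-ent}
(W'\cap O)^E\subset W,\qquad\text{equivalently}\qquad (O-W)^E\cap W'=\emptyset .
\end{equation}
Let $Z\to O$ be proper. A locally finite family of compact subsets of $Z$ is
\emph{controlled} if there is an entourage containing $S\times S$ for the image
$S$ of every member. A \emph{controlled homotopy equivalence} is a proper homotopy
equivalence in which all maps and homotopies move points, as seen in $O$, within
one entourage.

Let $\Lambda$ be a ring with involution. A \emph{geometric $\Lambda$--module} is a
free module $\Lambda[A]$ together with a proper map from the discrete set $A$ to
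$O$. A \emph{morphism} is a matrix whose nonzero entries lie over an entourage.
Duality is conjugate transposition. For $\epsilon=\pm1$, a nonsingular
\emph{$\epsilon$--quadratic form} is represented by a morphism $\theta$ for which
$\lambda=\theta+\epsilon\theta^*$ is an isomorphism. Two morphisms represent the
same form if they differ by some $\chi-\epsilon\chi^*$.

To keep track of control in homology, consider functors $F$ from the open subsets
of $O$ to abelian groups. Call $F$ \emph{negligible} if there is an entourage $E$
such that $F(W)\to F(W^E)$ is zero for all $W$. The negligible functors form a
Serre class, and we work in the quotient abelian category. There the natural map
from $F$ to $W\mapsto F(W^E)$ is an isomorphism. A geometric $\Z$--module gives the
functor $W\mapsto\Z[A|W]$, and morphisms of geometric modules give morphisms in the
quotient.

For a space $Z$ over $O$, let $H_j(Z)$ denote the functor $W\mapsto H_j(Z|W)$. For
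a map $Z\to Z'$ over $O$, define $H_j(Z',Z)$ using the mapping cylinder. These
objects fit into the usual exact sequences, and $H_*(Z',Z)=0$ for a controlled
homotopy equivalence. Suppose that $Z'$ is obtained from $Z$ by attaching a
controlled family of $j$--cells, indexed by $A$. For a suitable $E$, each $Z'|W$
lies in the union of $Z|W^E$ with the cells that meet $Z'|W$, and this union lies
in $Z'|W^E$. Hence
\begin{equation}\label{E-cells}
H_j(Z',Z)=\Z[A],\qquad H_i(Z',Z)=0\quad(i\neq j).
\end{equation}

\section{Controlled surgery groups}\label{S-surg}

Put
$$(B,\Lambda)=\begin{cases}(O,\Z)&\text{if $n$ is odd,}\\
(O\times S^1,\Z[t,t^{-1}])&\text{if $n$ is even,}\end{cases}$$
with $\bar t=t^{-1}$. Then $B$ has even dimension $2k\geq6$. As an ENR homology
manifold it satisfies controlled Poincar\'e duality over $O$, and the group ring
of its local fundamental group is $\Lambda$. Fix a homotopy equivalence
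$g\colon S^n\to X$. Its cone $\R^{n+1}\to O$, multiplied by $S^1$ if $n$ is even,
is a proper degree one map to $B$. With trivial bundles it is a normal map.

We quote two results. The first is the controlled form of the even-dimensional
theory of Wall \cite[Chapters 1 and 5]{Wa}, applied to this normal map. See Ferry
and Pedersen \cite{FP}, and Pedersen \cite{Pe} for continuous control.

\begin{thm}\label{T-surg}
There are a smooth oriented $2k$--manifold $M$, a proper degree one map
$p\colon M\to B$, and a controlled family of immersions $s_a\colon S^k\to M$
$(a\in A)$ with trivialized normal bundles, with the following properties.
\begin{itemize}
\item[(i)] If $(k+1)$--cells are attached to $M$ along the $s_a$, then $p$ extends
over them to a controlled homotopy equivalence.
\item[(ii)] The intersection and self-intersection numbers of the $s_a$ define a
nonsingular $(-1)^k$--quadratic form on $K=\Lambda[A]$.
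\item[(iii)] If this form pulls back to zero under a morphism $d\colon K_0\to K$,
then the images of the basis elements of $K_0$ are represented by a controlled
family of disjointly embedded framed spheres.
\end{itemize}
Any nonsingular form in the Witt class of the form in {\rm(ii)} arises in this
way, after the addition of a hyperbolic form.
\end{thm}

Part (iii) is the controlled Whitney trick. The last assertion comes from
connected sums with copies of $S^k\times S^k$ and a change of basis.

Write $\Z[\Z^{2k}]=\Lambda[\Z^{n+1}]$, with $t$ as the last variable when $n$ is
even. A free module of rank $q$ over this ring is a free $\Lambda$--module with $q$
basis elements at each lattice point of $\R^{n+1}$. The cone of $g$ makes it a
geometric $\Lambda$--module. This construction is additive and respects duality
and change of the coefficients $\Lambda$. We use the same symbol for a matrix over
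$\Z[\Z^{2k}]$ and the resulting morphism.

Recall that $L_{2k}(\Z[\Z^{2k}])=\bigoplus_j\binom{2k}{j}L_{2k-j}(\Z)$. The
summand $L_0(\Z)=\Z$ with $j=2k$ is generated by $E_8\times T^{2k}$. We call the
component of an element in this summand its \emph{top component}.

\begin{thm}[Ranicki \cite{Ra}; Carlsson and Pedersen \cite{CP}]\label{T-L}
\mbox{}
\begin{itemize}
\item[(i)] The Witt group of nonsingular $(-1)^k$--quadratic forms on geometric
$\Lambda$--modules is isomorphic to $\Z$. The class of a form over $\Z[\Z^{2k}]$ is
its top component.
\item[(ii)] The top component depends only on the underlying integral form with
basis placed on $\Z^{2k}\subset\R^{2k}$, up to isomorphisms which, with their
inverses, have bounded propagation.
\end{itemize}
\end{thm}

Indeed, the controlled $L$--groups are the reduced homology groups of $X$ with
coefficients in the $L$--spectrum of $\Lambda$, shifted by one. So the group in (i)
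is $L_{2k-n-1}(\Lambda)$, which is $L_0(\Z)$ or $L_1(\Z[t,t^{-1}])\cong L_0(\Z)$.
Decorations play no role, since the Whitehead and reduced lower $K$--groups of
$\Lambda$ vanish.

\begin{cor}\label{C-form}
Let $\Theta$ be a nonsingular $(-1)^k$--quadratic form over $\Z[\Z^{2k}]$ with top
component $\pm1$. In Theorem \ref{T-surg} we may take the form to be the sum of a
hyperbolic form and finitely many copies of $\Theta$ or $-\Theta$. \qed
\end{cor}

\section{Seifert matrices for $E_8$}\label{S-seif}

Let $R_r=\Z[t]/(t^r-1)$, and let $\Phi_j$ be the $j$th cyclotomic polynomial.

\begin{lem}\label{L-psi}
There is a matrix $\psi\in GL_q(\Z)$, for some $q$, such that $\psi+\psi^T$ is
unimodular of signature $8$ and $\psi+t\psi^T$ is invertible over $R_r$. If $r$ is
not divisible by $6$, $10$ or $15$, we may take $\psi=\psi_0$.
\end{lem}

\begin{proof}
A polynomial is a unit of $R_r$ exactly when its resultant with $t^r-1$ is $\pm1$.
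The resultant of $\Phi_i$ and $\Phi_j$ is $\pm1$ unless $i/j$ is an integral power
of a prime \cite{Ap}. Now $\det(\psi_0+t\psi_0^T)$ is the characteristic polynomial
$\Phi_{30}(t)$ of the Coxeter element of $E_8$. This proves the last assertion.

In general, let $N$ be the product of two distinct odd primes not dividing $r$.
Then $\Phi_N$ is a unit of $R_r$, it takes the value $1$ at $\pm1$, and its degree
$q\geq8$ is divisible by $4$. A sum of plane rotations gives an element of
$SO(q/2+4,q/2-4)$ with characteristic polynomial $\Phi_N$. Gross and McMullen
\cite{GM} proved that an element of $SO(a,b)$, $a\equiv b\pmod 8$, preserves an
even unimodular lattice if its characteristic polynomial is integral, irreducible
and of absolute value $1$ at $\pm1$. We obtain integer matrices $G$ and $h$, with
$G$ symmetric and unimodular of signature $8$, $h^TGh=G$, and $\det(t-h)=\Phi_N(t)$.
Put $\psi=G(1-h)^{-1}$. Then $\psi^T=-\psi h$. Therefore $\psi+\psi^T=G$ and
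$\psi+t\psi^T=\psi(1-th)$, as required.
\end{proof}

Fix such a $\psi$, and put $h=-\psi^{-1}\psi^T$. Then
\begin{equation}\label{E-h}
h^T\psi h=\psi,\qquad 1-th=\psi^{-1}(\psi+t\psi^T)\in GL_q(R_r).
\end{equation}

\section{Two explicit forms representing $E_8\times T^{2k}$}\label{S-forms}

The matrix $\alpha=\alpha(z,u)$ has determinant $1$, and $\alpha^{-1}\alpha^*$ has
determinant $1$ and trace $-2$. So $-\alpha^{-1}\alpha^*$ is unipotent. A tensor
product of unipotent matrices is unipotent. Hence the invertible matrix
$$\alpha^{(m)}=\alpha(z_1,z_2)\otimes\dots\otimes\alpha(z_{2m-1},z_{2m})$$
satisfies
\begin{equation}\label{E-almost}
(\alpha^{(m)})^*=(-1)^m\alpha^{(m)}(1+\beta),\qquad\beta\text{ nilpotent}.
\end{equation}

\begin{thm}[Mio and Ranicki {\cite[Sections 6--8]{MR}}]\label{T-MR}
If $\psi+\psi^T$ is unimodular of signature $8$, then $\psi\otimes\alpha^{(m)}$ is a
nonsingular $(-1)^m$--quadratic form representing
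$E_8\times T^{2m}\in L_{2m}(\Z[\Z^{2m}])$.
\end{thm}

The first form will be used when $n=2m-1$, so that $k=m$.

\begin{prop}\label{P-odd}
Let $\theta=\psi\otimes\alpha^{(m)}$. Then $\theta+(-1)^mt\theta^*$ is invertible
over $R_r[\Z^{2m}]$.
\end{prop}

\begin{proof}
Put $P=\psi+t\psi^T$. By \eqref{E-almost},
$$\theta+(-1)^mt\theta^*=(P\otimes\alpha^{(m)})\,(1+tP^{-1}\psi^T\otimes\beta).$$
The first factor is invertible and the second is unipotent.
\end{proof}

The second form will be used when $n=2m$, so that $k=m+1$. Call the last two
variables $z$ and $t$, and let $u$ be the $q\times q$ matrix $th$. Define
$$\Psi=\begin{pmatrix}\psi(1-z)&\psi(zu-z-u)\\ \psi&\psi(1-u)\end{pmatrix},\qquad
v=\begin{pmatrix}u-1\\1-z^{-1}\end{pmatrix},$$
$$\Theta=\Psi\otimes\alpha^{(m)},\qquad d=v\otimes1\colon F\to F\oplus F,$$
where $F$ is free of rank $2^mq$ over $\Z[\Z^{2m+2}]$.

\begin{prop}\label{P-even}
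The matrix $\Theta$ is a nonsingular $(-1)^{m+1}$--quadratic form with top component
$\pm1$, and $d^*\Theta d=0$. With $\lambda=\Theta+(-1)^{m+1}\Theta^*$, the sequence
$$0\longrightarrow F\stackrel{d}{\longrightarrow}F\oplus F
\stackrel{d^*\lambda}{\longrightarrow}F^*\longrightarrow0$$
becomes split exact on setting $t^r=1$.
\end{prop}

\begin{proof}
If $u$ were the scalar $t$, then $\Theta$ would be the form of Theorem \ref{T-MR}
for $T^{2m+2}$, up to the order of the basis. Regard both matrices as integral
forms on $\Z^{2m+2}$, and call the $t$--coordinate the level. By \eqref{E-h},
$\psi h^{j-i}=(h^i)^T\psi h^j$. So the two integral forms are congruent by the
automorphism which acts as $h^j$ on level $j$. This automorphism has propagation
zero. It follows that $\lambda$ has an inverse of bounded propagation. The inverse
is translation invariant, so it is a matrix over the group ring. The top component
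is given by Theorem \ref{T-L}(ii).

By \eqref{E-h} again, $u^*\psi=\psi u^{-1}$. Thus $v^*\Psi v$ is $\psi$ times the
result of computing $v^*\alpha(z,u)v$ with $u$ treated as a scalar variable. But
$$\alpha(z,u)\,v=\begin{pmatrix}(z^{-1}-1)u\\(u-1)z^{-1}\end{pmatrix},$$
and $(u^{-1}-1)(z^{-1}-1)u+(1-z)(u-1)z^{-1}=0$. Hence $d^*\Theta d=0$.

When $t^r=1$ the matrix $u-1$ is invertible. Then $d$ is split injective and
$d^*\lambda$ is split surjective. The homology at the middle term is a projective
module of rank zero over a commutative ring, so it vanishes.
\end{proof}

\section{The complement in odd dimensions}\label{S-odd}

\begin{defn}\label{D-knot}
A \emph{knot complement} is a smooth oriented $(n+2)$--manifold $U$, with a proper
degree one map $f\colon U\to O\times S^1$, satisfying the following conditions.
\begin{itemize}
\item[(K1)] $U$ is connected, and $f$ is an isomorphism on $\pi_1$.
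\item[(K2)] Each neighbourhood $W$ in $C$ of a point of $X$ contains a neighbourhood
$W'$ such that: $U|W'$ contains a loop of degree one over $S^1$; any two points of
$U|W'$ are joined by a path in $U|W$; and every loop of degree zero in $U|W'$ is
null-homotopic in $U|W$.
\item[(K3)] $H_*(O\times S^1,U)=0$, in the sense of Section \ref{S-alg}.
\end{itemize}
We write $U_r$ for the cover of $U$ induced by the $r$--fold cover of $S^1$. It
again has a proper degree one map to $O\times S^1$.
\end{defn}

Conditions (K1) and (K2) make sense for any space over $O\times S^1$. They hold for
$O\times S^1$ itself, since $X$ is an ENR. They are invariant under controlled
homotopy equivalence. By cellular approximation and \eqref{E-ent}, they are also
invariant under attaching or deleting a controlled family of cells of dimension at
least $3$.

\begin{prop}\label{P-compodd}
If $n$ is odd, there is a $U$ such that $U$ and $U_r$ are both knot complements.
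\end{prop}

\begin{proof}
Let $n=2m-1$ and $\epsilon=(-1)^m$. Apply Corollary \ref{C-form} to
$\psi\otimes\alpha^{(m)}$. We obtain $p\colon M^{2m}\to O$, spheres $s_a$, and an
integer matrix $\theta$ representing their quadratic form, such that
\begin{equation}\label{E-inv}
\theta+\epsilon t\theta^T\text{ is an isomorphism of geometric $R_r$--modules.}
\end{equation}
For the summands $\pm\psi\otimes\alpha^{(m)}$ this is Proposition \ref{P-odd}. For
the hyperbolic summand use $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

\medskip\noindent\emph{Step 1: realizing $\theta$ by crossings.}
Put the $s_a$ in general position. At each double point, call one sheet upper and
the other lower. Let $\theta'_{ab}$ be the sum of the intersection signs of the
ordered pairs (upper sheet, lower sheet), over the double points with upper sheet
in $s_a$ and lower sheet in $s_b$. Then $\theta'+\epsilon\theta'^T$ is the
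intersection matrix, and $\theta'_{aa}$ represents the self-intersection number of
$s_a$. So $\theta-\theta'=\chi-\epsilon\chi^T$ for a morphism $\chi$.

A finger move of $s_a$ through $s_b$ creates two double points of opposite signs;
we allow $a=b$. Make the finger the upper sheet at one of them and the lower sheet
at the other. This adds $\pm(e_{ab}-\epsilon e_{ba})$ to $\theta'$, where $e_{ab}$
is the matrix unit, and either sign can be had. By Theorem \ref{T-surg}(i), the
pairs of spheres with $\chi_{ab}\neq0$ can be joined by a controlled family of
arcs. We take the arcs disjoint, with interiors missing the spheres. After
$|\chi_{ab}|$ finger moves for each pair, we have $\theta'=\theta$.

\medskip\noindent\emph{Step 2: surgery.}
Choose smooth functions $\ell_a\colon S^m\to(0,1)$ such that at each double point
the upper sheet has the greater value. The maps $(s_a,\ell_a)$ are disjoint
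embeddings in $M\times I$. Their images $\Sigma_a$ are framed by the framing of
$s_a$ and the vertical direction. Let $Q$ be the result of surgery on $M\times I$
along all the $\Sigma_a$, and let $T$ be the trace. The null-homotopies of Theorem
\ref{T-surg}(i) extend $p\times1$ to a map $T\to O\times I$, whose first component
is a controlled homotopy equivalence. Identifying the two ends of $Q$ gives a
manifold $U$ with a proper degree one map to $O\times S^1$. The cover $U_r$ is a
cyclic union of $r$ copies of $Q$.

The trace of the surgery from $M\times S^1$ to $U_r$ is obtained from either end by
attaching $(m+1)$--cells. The map $M\times S^1\to O\times S^1$ becomes a controlled
homotopy equivalence on attaching cells of dimensions $m+1$ and $m+2$. All these
families are controlled. So $U_r$ satisfies (K1) and (K2).

\medskip\noindent\emph{Step 3: homology.}
By \eqref{E-cells}, $H_*(O,M)$ and $H_*(O,Q)=H_*(T,Q)$ are concentrated in degree
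$m+1$, where each is $\Z[A]$. The boundary maps take the basis elements to the
spheres $s_a\subset M$ and to the belt spheres $c_a\subset Q$, respectively. Since
$p$ has degree one, $H_*(M)\to H_*(O)$ is onto by Poincar\'e duality. So is
$H_*(Q)\to H_*(O)$, and therefore $H_{m+1}(O,Q)\to H_m(Q)$ is injective. The maps
$$i_0,i_1\colon H_{m+1}(O,M)\to H_{m+1}(O,Q)$$
induced by the two ends of $Q$ can thus be computed in $H_m(Q)$.

Push $s_a$ off itself along its first normal vector, obtaining $s_a'$. Let
$\Sigma_a'$ be the corresponding parallel copy of $\Sigma_a$. It bounds a disc in
$Q$. The vertical cylinder from $s_a'\times0$ up to $\Sigma_a'$ meets $\Sigma_b$ at
the crossings where $s_a$ is upper and $s_b$ is lower. The signed count is
$\theta_{ab}$, up to a sign independent of $a$ and $b$. The cylinder from
$\Sigma_a'$ up to $s_a'\times1$ meets $\Sigma_b$ at the other crossings, with count
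$\epsilon\theta_{ba}$ and the same overall sign. This holds for $a=b$ too, since
each double point of $s_a$ contributes one point to each cylinder.

Removing a small disc around a point of intersection with $\Sigma_b$ produces a
boundary sphere homologous to $\pm c_b$. So, with the $c_b$ suitably oriented,
$$[s_a\times0]=\sum_b\theta_{ab}[c_b],\qquad
[s_a\times1]=-\epsilon\sum_b\theta_{ba}[c_b].$$
These homologies have controlled supports. Thus $i_0=\theta$ and
$i_1=-\epsilon\theta^T$, acting on rows.

Cut $U_r$ into its $r$ copies of $Q$, and cut $O\times S^1$ correspondingly. The
relative Mayer--Vietoris sequence is
$$\cdots\to H_j(O,M)\otimes R_r\xrightarrow{\,i_0-ti_1\,}H_j(O,Q)\otimes R_r
\to H_j(O\times S^1,U_r)\to\cdots,$$
for a suitable generator $t$ of the covering group. By \eqref{E-inv}, $i_0-ti_1$ is
an isomorphism. This proves (K3) for $U_r$. Setting $t=1$ in \eqref{E-inv}, the
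same arguments apply to $U$.
\end{proof}

\section{The complement in even dimensions}\label{S-even}

\begin{prop}\label{P-compeven}
If $n$ is even, there is a $U$ such that $U$ and $U_r$ are both knot complements.
\end{prop}

\begin{proof}
Now $B=O\times S^1$ and $2k=n+2$. Apply Corollary \ref{C-form} to the form $\Theta$
of Proposition \ref{P-even}. We obtain $p\colon M^{2k}\to B$, with intersection
pairing $\lambda$ on $K$. There is a morphism $d\colon K_0\to K$ which pulls the
quadratic form back to zero, and for which
\begin{equation}\label{E-exact}
0\to K_0\otimes_\Lambda R_r\xrightarrow{\,d\,}K\otimes_\Lambda R_r
\xrightarrow{\,d^*\lambda\,}K_0^*\otimes_\Lambda R_r\to0
\end{equation}
is split exact. On the summands $\pm\Theta$ take the map of Proposition
\ref{P-even}, and on the hyperbolic summand take the inclusion of a lagrangian.

By Theorem \ref{T-surg}(iii), the basis of $K_0$ is represented by a controlled
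family of disjoint framed $k$--spheres. Let $U$ be the result of surgery on them,
and let $T$ be the trace. The spheres have controlled null-homotopies in $B$, by
Theorem \ref{T-surg}(i). So $p$ extends over $T$, and its restriction to $U$ is
proper of degree one. The trace is obtained from $M$ by attaching $(k+1)$--cells,
and from $U$ by attaching $k$--cells. Since $k\geq3$, both $U$ and $U_r$ satisfy
(K1) and (K2).

Let the subscript $r$ denote $r$--fold covers. By \eqref{E-cells}, the only nonzero
homology of the three pairs below is
\begin{gather*}
H_{k+1}(T_r,M_r)=K_0\otimes_\Lambda R_r,\qquad
H_{k+1}(B_r,M_r)=K\otimes_\Lambda R_r,\\
H_k(T_r,U_r)=K_0^*\otimes_\Lambda R_r.
\end{gather*}
As before, $H_{k+1}(B_r,M_r)$ injects into $H_k(M_r)$, because $p$ has degree one.
So the map from the first of these objects to the second is $d$. Thus
$H_*(B_r,T_r)$ is the cokernel of $d$, placed in degree $k+1$.

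The image in $H_k(T_r,U_r)$ of a $k$--cycle of $M_r$ is given by its intersection
numbers with the attaching spheres. So the boundary map
$H_{k+1}(B_r,T_r)\to H_k(T_r,U_r)$ is induced by $\pm d^*\lambda$. It is an
isomorphism by \eqref{E-exact}, and hence $H_*(B_r,U_r)=0$. The sequence
\eqref{E-exact} remains split exact on setting $t=1$, so the same holds for $U$.
\end{proof}

\section{The compactification}\label{S-comp}

Let $f\colon U\to O\times S^1$ be a knot complement, and put $Y=U\sqcup X$. The map
$U\to O$ and the identity of $X$ define a map $Y\to C$. Topologize $Y$ so that $U$
is open and the sets $Y|W$, for $W$ a neighbourhood of $x\in X$ in $C$, form a
neighbourhood basis at $x$. Then $Y$ is a closed subspace of $U^+\times C$, where
$U^+$ is the one-point compactification. So $Y$ is compact and metrizable. It has
dimension $n+2$ by the countable sum theorem, and $U$ is dense in it by (K2).

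The same construction applied to $O\times S^1$ gives the join $J=X*S^1$. This is an
ENR homology $(n+2)$--manifold, homotopy equivalent to $S^{n+2}$. The map $f$
extends by the identity of $X$ to a map $\bar f\colon Y\to J$.

\begin{thm}\label{T-sphere}
The space $Y$ is homeomorphic to $S^{n+2}$.
\end{thm}

We prove three lemmas first.

\begin{lem}\label{L-discs}
For every $\eta>0$ there is a $\delta>0$ with the following properties.
\begin{itemize}
\item[(a)] Points of $U$ at distance less than $\delta$ are joined by a path in $U$
of diameter less than $\eta$.
\item[(b)] A loop in $U$ of diameter less than $\delta$ bounds a singular disc in
$Y$ of diameter less than $\eta$ which meets $X$ in at most one point. This point
can be chosen outside any given finite set.
\end{itemize}
Moreover, $Y$ is $LC^1$.
\end{lem}

\begin{proof}
By compactness it suffices to prove (a) and (b) near each point of $Y$. Near a
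point of $U$ they are clear. Near $x\in X$, (a) is part of (K2).

For (b), note that by two applications of (K2), loops of equal degree in $U$ lying
close enough to a point of $X$ are freely homotopic in $U$ within any prescribed
neighbourhood of that point. Let $\gamma_0$ be a loop in $U$ close to $x$. Choose
$x'\in X$ close to $x$ and outside the given finite set. By (K2) there are loops
$\gamma_1,\gamma_2,\dots$ in $U$, of the same degree as $\gamma_0$, which converge
to $x'$. They can be chosen so that consecutive loops are joined by homotopies in
$U$ which stay near $x$ and also converge to $x'$. These homotopies, together with
the point $x'$, form the required disc.

Now let $\gamma\colon S^j\to Y$ have small image, where $j=0$ or $1$. Triangulate
the interior of $D^{j+1}$ so that the diameters of the simplices tend to zero at
the boundary. Send each vertex to a point of $U$ close to the image under $\gamma$
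of a nearest boundary point, with errors tending to zero at the boundary. Extend
over the edges by (a) and over the triangles by (b). We may do this so that the
diameters of the images tend to zero at the boundary. The result is a continuous
extension of $\gamma$ with small image.
\end{proof}

In the next lemma, cohomology is sheaf cohomology with integer coefficients.

\begin{lem}\label{L-coh}
The map $\bar f$ is an isomorphism on cohomology. For $x\in X$, it induces a
pro-isomorphism between the systems $\{H_c^*(J|W)\}$ and $\{H_c^*(Y|W)\}$, indexed
by the open neighbourhoods $W$ of $x$ in $C$. The space $Y$ is cohomologically
locally connected in all dimensions.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the cone of $\Z_J\to R\bar f_*\Z_Y$. Its stalks vanish on $X$.
For $W\subset O$ open, put $G^j(W)=H_c^j(J|W;\mathcal G)$. Since $f$ is proper of
degree one, Poincar\'e duality shows that $f^*$ is split injective on $H_c^j(J|W)$.
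It also identifies the cokernel, which is $G^j(W)$, with the kernel of
$$f_*\colon H_{n+2-j}(U|W)\to H_{n+2-j}(W\times S^1),$$
naturally in $W$. By (K3) there is therefore an entourage $E$ such that
$G^*(W)\to G^*(W^E)$ is zero for all $W$.

Taking $W=O$ gives $H^*(J;\mathcal G)=G^*(O)=0$, which is the first assertion. For
$W$ open in $C$ we have $H_c^*(J|W;\mathcal G)=G^*(W\cap O)$. By \eqref{E-ent} these
groups form a pro-zero system at $x$, which is the second assertion.

Let $D$ be a closed neighbourhood of $x$ in $C$. Since $H^*(J;\mathcal G)=0$, there
is a natural isomorphism $H^j(J|D;\mathcal G)\cong G^{j+1}(O-D)$. By \eqref{E-ent}
there is a closed neighbourhood $D'\subset D$ with $(O-D)^E\subset O-D'$. So the
restriction $H^*(J|D;\mathcal G)\to H^*(J|D';\mathcal G)$ is zero. Hence the
restriction to $Y|D'$ of any class in $\widetilde H^*(Y|D)$ comes from
$\widetilde H^*(J|D')$. As $J$ is locally contractible, all such classes vanish on
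$Y|D''$ for a smaller neighbourhood $D''$. Points of $U$ have Euclidean
neighbourhoods, so this proves the last assertion.
\end{proof}

\begin{lem}\label{L-hm}
The space $Y$ is an ENR homology $(n+2)$--manifold, homotopy equivalent to
$S^{n+2}$, with the disjoint discs property.
\end{lem}

\begin{proof}
By the universal coefficient theorem, a composite of two maps of compacta, each
zero on reduced cohomology, is zero on reduced Steenrod homology. It is then zero
on reduced \v Cech homology, which is a quotient of Steenrod homology. So by Lemma
\ref{L-coh}, $Y$ is locally connected in \v Cech homology in all dimensions.
Hurewicz \cite{Hu} proved that an $LC^1$ compactum with this property is $LC^j$ for
all $j$. A finite-dimensional compactum which is $LC^j$ for all $j$ is an ENR
\cite{Bo}.

In an ENR, the local homology at a point is the direct limit of the Borel--Moore
homology of its open neighbourhoods. These groups are computed from $H_c^*$ by
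universal coefficients \cite[Chapter V]{Bre}. So Lemma \ref{L-coh} gives
$H_*(Y,Y-x)\cong H_*(J,J-x)$ for $x\in X$. Hence $Y$ is a homology manifold.

By Lemma \ref{L-discs}(a), every loop in $Y$ can be approximated by, and so is
homotopic to, a loop in $U$. By (K1) and (K2), $\pi_1(U)$ is generated by the
conjugacy class of an arbitrarily small loop. Such a loop is null-homotopic in $Y$.
Thus $Y$ is simply connected. It has the cohomology of $J$, so it is a homotopy
sphere.

Finally, consider two maps $D^2\to Y$, and triangulate $D^2$ finely. Approximate
both maps on the vertices by maps into $U$. Extend over the edges and triangles by
Lemma \ref{L-discs}, using a different point of $X$ for each triangle of either
disc. The two new discs meet in a compact subset of $U$. Since $U$ is a manifold of
dimension at least $6$, general position in $U$ makes them disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-sphere}]
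The open subset $U$ is a manifold, so $\imath(Y)=1$. By Quinn \cite{Q83,Q87}, $Y$ is
a cell-like image of a manifold. By Lemma \ref{L-hm} and Edwards \cite{Ed,Da}, it
is a manifold. It is a homotopy sphere of dimension at least $6$, and so it is a
sphere \cite{Ne}.
\end{proof}

\section{Exotic homology manifolds in spheres}\label{S-main}

\begin{thm}\label{T-main}
Let $X$ be a closed ENR homology $n$--manifold homotopy equivalent to $S^n$, with
$n\geq4$, and let $r\geq2$. There is an action of $\Z/r$ on $S^{n+2}$ whose fixed
set is homeomorphic to $X$ and which is free off the fixed set. The orbit space is
homeomorphic to $S^{n+2}$.
\end{thm}

\begin{proof}
Take $U$ from Proposition \ref{P-compodd} or \ref{P-compeven}. By Theorem
\ref{T-sphere}, both $U_r\cup X$ and $U\cup X$ are homeomorphic to $S^{n+2}$. The
covering translations act freely on $U_r$ and commute with the map to $O$. They
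therefore extend by the identity of $X$ to homeomorphisms of $U_r\cup X$. The orbit
space is $U\cup X$.
\end{proof}

The next fact is folklore. We include a proof to show that the codimension cannot
be lowered.

\begin{prop}\label{P-one}
A closed connected ENR homology $n$--manifold $X\subset S^{n+1}$, $n\geq5$, has
$\imath(X)=1$.
\end{prop}

\begin{proof}
By Alexander duality, $X$ is orientable and $S^{n+1}-X$ has two components. Let
$D_+$ and $D_-$ be their unions with $X$. These are ENRs, because their union and
their intersection are \cite{Bo}. Alexander duality also gives
$H_n(D_\pm)=H_{n+1}(D_\pm)=0$. So the Mayer--Vietoris boundary
$H_{n+1}(S^{n+1})\to H_n(X)$ is an isomorphism. The local boundary map at each
$x\in X$ is then an isomorphism too, and it follows that $H_*(D_+,D_+-x)=0$.

Thus $D_+\cup_X(X\times[0,1))$ is a connected ENR homology $(n+1)$--manifold. One
of its nonempty open subsets is a manifold, and another is $X\times(0,1)$. Computing
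its index on each gives $\imath(X)=1$.
\end{proof}

\begin{cor}\label{C-main}
For every $n\geq6$ and every $i\in1+8\Z$ there is a closed ENR homology
$n$--manifold of index $i$ in $\R^{n+2}$. For $i\neq1$ there is none in $\R^{n+1}$.
\end{cor}

\begin{proof}
Apply Theorem \ref{T-main} to a homotopy sphere of index $i$ given by
\cite{BFMW93,BFMW96}, and delete a point of its complement in $S^{n+2}$. The second
assertion is Proposition \ref{P-one}.
\end{proof}

\end{document}
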